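# Symplectic cohomology deforms to a completion of quantum cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a simple crossings divisor in a closed monotone symplectic manifold $M$, supporting an anticanonical $\mathbb Q$-divisor with positive coefficients. Borman, Sheridan and Varolgunes constructed a spectral sequence starting from the symplectic cohomology of $M\setminus D$. They showed that it converges to quantum cohomology when no coefficient exceeds $1$. We find its limit for arbitrary coefficients, over any Noetherian ring: it is the completion of quantum cohomology at the components whose coefficient exceeds $1$. This completion is also the relative symplectic cohomology of the skeleton. Over a field we obtain two of their conjectures. Over $\mathbb Z$ the predicted limit has to be corrected.

## 1. Introduction

### 1.1. Geometric setup

We work in the setting of [BSV]. Thus $(M^{2n},\omega)$ is closed, with $[\omega]=2\kappa c_1(TM)$ and $\kappa>0$. The divisor $D=\bigcup_{i=1}^ND_i$ is orthogonal with simple crossings, and
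$$2c_1(TM)=\sum_i\lambda_i[D_i],\qquad \lambda_i\in\mathbb Q_{>0},$$
where $[D_i]$ is the Poincaré dual class.

On $X=M\setminus D$ we fix a primitive of $\omega$ with wrapping numbers $\kappa\lambda_i$, adapted to a system of commuting Hamiltonians [BSV, §2]. Let $Z$ be its Liouville field and $\mathbb L$ its skeleton. Let $\rho^0:M\to[0,1]$ be the continuous function which is $0$ on $\mathbb L$, is $1$ on $D$, and satisfies $Z\rho^0=\rho^0$. For $0\le\sigma<1$ put $K_\sigma=\{\rho^0\le\sigma\}$, so that $K_0=\mathbb L$.

Let $\Bbbk$ be a Noetherian commutative ring. Write $A=a_0\mathbb Z$ for the group generated by the $\lambda_i$, and $\Lambda=\Bbbk[A]$, with $e^b$ in degree $b$ and $q=e^{a_0}$. Let $Q=QH^*(M;\Lambda)$, with the quantum product. Define
$$\sigma_i=1-\frac2{\lambda_i},\qquad I_\sigma=\{i:\sigma_i>\sigma\},\qquad \mathfrak m_\sigma=\big([D_i]:i\in I_\sigma\big)\subset Q,$$
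and let
$$\widehat Q_\sigma=\varprojlim_m Q/\mathfrak m_\sigma^m$$
be the degreewise completion. If $\Bbbk$ is Artinian, for instance a field, then $\widehat Q_\sigma$ is the common generalized kernel of the operators $[D_i]\star$ for $i\in I_\sigma$. For $\sigma=0$ this kernel is called $QH^*(M;\Lambda)_{crit}$ in [BSV].

### 1.2. The limit of the spectral sequence

Theorem B of [BSV] provides a filtered complex $(\widetilde{SC}_\Lambda,\partial)$, with cohomology $Q$, which deforms the symplectic cochains of $X$. Its spectral sequence has
$$E_1^{j,k}=SH^{k+j(1+a_0)}(X;\Bbbk)\otimes q^{-j}.$$
Their Theorem C states that it converges to $Q$ if all $\lambda_i\le2$. We remove this hypothesis. Let $\overline{SC}_\Lambda$ denote the degreewise completion of $\widetilde{SC}_\Lambda$.

**Theorem A.** *For arbitrary positive weights, $H^*(\overline{SC}_\Lambda,\partial)\cong\widehat Q_0$, and the spectral sequence converges to $\widehat Q_0$. If $\Bbbk$ is Artinian, it degenerates at a finite page and its limit is $QH^*(M;\Lambda)_{crit}$.*

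Convergence means that each term supports only finitely many nonzero outgoing differentials, and that $E_\infty$ is the associated graded of a complete, separated and exhaustive filtration of $\widehat Q_0$. Orthogonality of $D$ is no restriction here, by [BSV, Remark 2.2].

For Artinian $\Bbbk$, Theorem A is [BSV, Conjecture 1.20]. That conjecture is false for $\Bbbk=\mathbb Z$; see Example 1.1.

### 1.3. Rigidity results

**Theorem B.** *For every $\sigma\in[0,1)$, the restriction map $Q\to SH^*_M(K_\sigma;\Lambda)$ identifies its target with $\widehat Q_\sigma$. In particular $SH^*_M(\mathbb L;\Lambda)\cong H^*(\overline{SC}_\Lambda,\partial)$.*

The last assertion was predicted in [BSV, Remark 1.21].

Now suppose that $\Bbbk$ is Artinian. For $S\subset\{1,\dots,N\}$, let $a_S\in Q^0$ be the idempotent of the summand on which $[D_i]$ is invertible for $i\in S$ and nilpotent for $i\notin S$. Put $\sigma(S)=\max(\{0\}\cup\{\sigma_i:i\in S\})$.

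**Theorem C.** *If $a_S\ne0$, then the level set $\{\rho^0=\sigma(S)\}$ is $a_S$-superheavy. It is also $a_S$-$SH$-full: $a_S\cdot SH^*_M(K';\Lambda)=0$ for every compact $K'$ disjoint from it.*

Summing over the $S$ with $\sigma(S)=0$ shows that $\mathbb L$ is $a$-$SH$-full, where $a$ generates $QH^*(M;\Lambda)_{crit}$. This is [BSV, Conjecture 1.24].

### 1.4. Examples

**Example 1.1.** For a conic in $\mathbb{CP}^2$ we have $\lambda=3$, $[D]=2H$ and $Q=\Lambda[H]/(H^3-q^2)$. Over a field the limit is $Q$ in characteristic $2$, and zero otherwise. Over $\mathbb Z$ it is $\mathbb Z_2[q^{\pm1},H]/(H^3-q^2)$, where $\mathbb Z_2$ denotes the $2$-adic integers. The generalized kernel of $[D]\star$ over $\mathbb Z$ is zero.

**Example 1.2.** Let $M\subset\mathbb{CP}^{n+1}$ be a hypersurface of degree $d$. Let $D$ consist of $N<n+2-d$ generic hyperplane sections, with equal weights. All weights exceed $2$, so over a field the limit is the generalized kernel of the hyperplane class. This agrees with the mirror symmetry prediction of [BSV, §1.7.5].

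### 1.5. Earlier work

The conjectural limit was suggested to the authors of [BSV] by Pomerleano and Seidel. The observation that $[D_i]$ should be topologically nilpotent when $\lambda_i>2$ appears in [BSV, §1.6.2].

The deformation has since been described by a Maurer–Cartan element, in [PS] for smooth anticanonical $D$ and in [BES] for simple crossings. The identification with quantum cohomology in [BES] assumes $\lambda_i\le2$. We do not treat their $L_\infty$ model. Gathercole [Ga] proved that $K_\sigma$ is superheavy when $I_\sigma=\emptyset$, and allows more singular divisors.

The closest work with weights above $2$ is that of Jo and Kang [JK], where $D$ is smooth. They compute the relative symplectic cohomology of circle bundles around $D$, over $\mathbb Z$, in terms of the quantum cohomology of $D$. They deduce that over a field only the skeleton and one critical circle bundle matter, and that $\mathbb L$ is $SH$-full over $\mathbb Z/k$ when $D$ has degree $k\ge2$. See also [DG] for balls in $\mathbb{CP}^n$, and [EP] for the diagonal in $\mathbb{CP}^1\times\mathbb{CP}^1$. Our results allow crossings and unequal weights, and give the answer in terms of the ring $Q$.

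Several tools are borrowed.

- The gauge transformation in §4.2 is Seidel's [Se]. Ritter [Ri] used it to obtain invertible elements of symplectic cohomology. Versions for a circle action defined only near a contact boundary appear in [Ue, GS].
- Our low energy arguments follow local Floer theory [GG, GP] and the barriers of [Va].
- The class in §4.1 is a relative of the Borman–Sheridan class [To].
- Lemma 2.1 is the contact Fukaya trick of [TV].

### 1.6. Outline of proofs

We show that $\mathfrak m_\sigma$ is topologically nilpotent on $K_\sigma$ and acts like the unit ideal away from it.

For each $i$ we construct, in §3, a Hamiltonian $G$ which makes one full turn around $D_i$ on a large region $\Sigma$. As $i$ varies, the interiors of these regions cover any given compact subset of $M\setminus\mathbb L$. In §4.1 we represent $[D_i]$ by an explicit Floer cocycle for $G$.

The main step is §4.2. If two Hamiltonians differ only inside $\Sigma$, this cocycle acts by an isomorphism on the cone of the continuation map between them. Hence $[D_i]$ is invertible on the cone, up to an action error that is independent of the two Hamiltonians. In §5 we apply this one component at a time, using a partition of unity by commuting functions.

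## 2. Filtered Floer cohomology

### 2.1. Conventions

We follow [BSV, §3]. A capped orbit has action $\mathcal A=\int H+\int u^*\omega$. The differential and monotone continuation maps do not decrease action. Multiplication by $e^b$ adds $\kappa b$ to the action. Each Floer complex has finite rank in each degree. We write $o(1)$ for a quantity tending to zero with the size of a perturbation.

For continuous $H$ and compact $K$, set
$$P^p(H)=\varinjlim_{H'<H}H^*\big(CF(H')^{>p}\big),\qquad P^p(K)=\varinjlim_{H'|_K<0}H^*\big(CF(H')^{>p}\big),$$
with $H'$ nondegenerate. If $H$ is smooth and $p$ is outside its action spectrum, any sufficiently small perturbation of $H$ computes $P^p(H)$.

There are structure maps $P^{p'}\to P^p$ for $p'\ge p$. We have $P^p=\varinjlim_{\delta\downarrow0}P^{p+\delta}$, and PSS identifies $\varinjlim_{p\to-\infty}P^p$ with $Q$. A class *lifts to level $p$* if it comes from $P^p$, and *dies at level $p$* if its image in $P^p$ is zero.

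The group $P^p(0)\subset Q$ is spanned by the $H^*(M)e^b$ with $\kappa b>p$. Let $Q_+$ be the subring spanned by those with $b\ge0$.

The spectral invariant $c(a;H)$ is the supremum of the levels to which $a$ lifts. A compact set $K$ is *$a$-superheavy* if $\lim_m c(a;mH)/m\ge\min_KH$ for all $H\in C^\infty(M)$; see [EnP, MSV].

### 2.2. Cones and products

We use the following standard structures. See [MS, Chapter 12], and [Va, AGV] for the versions with cones and higher homotopies.

**(F1)** For $H_0\le H_1$, the cone of the continuation map defines groups $W^p(H_0,H_1)$. They fit into the long exact sequences of a pair and of a triple.

**(F2)** For Poisson commuting autonomous Hamiltonians there are products
$$P^{p'}(G)\otimes P^p(H)\to P^{p+p'}(H+G),$$
$$P^{p'}(G)\otimes W^p(H_0,H_1)\to W^{p+p'}(H_0+G,H_1+G).$$
They are associative, compatible with continuation and with (F1), and lift the quantum product. Multiplication by the unit is continuation.

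Before perturbation, the product uses the flat connection $H\alpha+G\beta$ on a pair of pants. Here $\alpha$ and $\beta$ are closed. Each equals $dt$ near its own input and near the output, and vanishes near the other input.

A class given compatibly in $P^{c-\delta}(G)$ for all $\delta>0$ acts with shift exactly $c$; we say it *has level $c$*. In particular $Q_+$ acts on all the groups above.

Call a system $V^\bullet$ *$C$-trivial* if all maps $V^{p+C}\to V^p$ vanish. Call $x\in Q_+$ *$C$-invertible* on $V$ if its kernel and cokernel are $C$-trivial. We will use three elementary facts.

- For $b\ge0$, $e^b$ is $\kappa b$-invertible.
- If a product of commuting elements is $C$-invertible, then so is each factor.
- The property passes from two terms of a long exact sequence to the third, with $C$ multiplied by a universal constant. This is the five lemma.

### 2.3. Rescaling a neck

Let $\rho\ge0$ be continuous on $M$, smooth off $\mathbb L=\rho^{-1}(0)$, and satisfy $Z\rho=\rho$. A *neck* is a region $\{t_1\le\rho\le t_2\}$ with $t_1>0$ and $\{\rho\le t_2\}\subset X$. Floer data on a cylinder or plane are *adapted* if, on the neck, $J$ is of contact type and $H=\ell\rho+\nu$. Here $\ell$ and $\nu$ depend only on the cylinder coordinate $s$.

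For $0<\mu\le1$, choose a diffeomorphism $\phi_\mu$ which is the time $\log\mu$ Liouville flow on $\{\rho\le t_1\}$ and the identity on $\{\rho\ge t_2\}$. In between, it moves points along flow lines so that $\rho\circ\phi_\mu$ is an increasing function of $\rho$. Put $J^\mu=\phi_{\mu*}J$ and
$$H^\mu=\begin{cases}\mu H\circ\phi_\mu^{-1}&\rho\le\mu t_1,\\ \ell\rho+\mu\nu&\mu t_1\le\rho\le t_2,\\ H-(1-\mu)\nu&\rho\ge t_2.\end{cases}$$

**Lemma 2.1.** *The map $\phi_\mu$ identifies the Floer complexes, continuation maps and PSS maps of $(H,J)$ with those of $(H^\mu,J^\mu)$. The new actions are*
$$\mathcal A^\mu=\mu\mathcal A+(1-\mu)\kappa\,u\cdot\lambda\quad\text{inside the neck},\qquad \mathcal A^\mu=\mathcal A-(1-\mu)\nu\quad\text{outside it},$$
*where $u\cdot\lambda=\sum_k\lambda_k\,u\cdot D_k$. If $H$, $\ell$ and $-\nu$ are nondecreasing in $s$, then so is $H^\mu$.*

*Proof.* On the neck, $\phi_\mu$ preserves the Reeb field and the contact distribution. Elsewhere it is conformally symplectic. So $J^\mu$ is compatible with $\omega$, and $\phi_{\mu*}X_H=X_{H^\mu}$. Also $\phi_\mu$ is isotopic to the identity relative to a neighbourhood of $D$.

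Inside the neck, $\mathcal A-\kappa\,u\cdot\lambda$ is the exact action, which scales by $\mu$. Outside, the Hamiltonian changes by a constant. For monotonicity in the middle region, note that $\rho\,\partial_s\ell+\mu\,\partial_s\nu\ge\mu(t_1\partial_s\ell+\partial_s\nu)\ge0$. The other two regions are clear. ∎

## 3. Special Hamiltonians

### 3.1. Radial Hamiltonians

Recall from [BSV, §§4.1–4.2] the open sets $U_k=UD_k^{max}$, which cover $M\setminus\mathbb L$, and the functions $r_k:U_k\to[0,\kappa\lambda_k)$. They arise by extending the commuting Hamiltonians, of radius $R$, along the Liouville flow. They generate commuting circle actions, and the stabilizer of a point is the product of the circles with $r_k=0$.

Put $\rho_k=1-r_k/\kappa\lambda_k$, extended by zero, and $\boldsymbol\rho=(\rho_1,\dots,\rho_N)$. Then $Z\rho_k=\rho_k$ and $\rho^0=\max_k\rho_k$.

The function $\rho_k$ need not be continuous. Take $\epsilon_0=R/(2\kappa\max_k\lambda_k)$. Outside $\mathbb L$, the set $\{\rho_k\ge(1-\epsilon_0)\rho^0\}$ lies in the set $UD_k^{1/2,max}$ of [BSV], which is closed in $M\setminus\mathbb L$ and contained in $U_k$. So it is itself closed there, and $\rho_k$ is smooth near it. Call $k$ *active* where $\rho_k>(1-\epsilon_0)\rho^0$.

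Let $\mathcal R$ consist of the functions $H=F(\boldsymbol\rho)$, where $F$ is smooth, is constant near $0$, and has $\partial_kF=0$ wherever $k$ is not active. This is a Poisson commutative algebra of smooth functions on $M$.

The flow of $H$ rotates around $D_k$ with speed $v_k=\partial_kF/\kappa\lambda_k$. A point is one-periodic exactly when $v_k\in\mathbb Z$ for every $k$ with $r_k\ne0$.

### 3.2. Action and index

Each orbit $\gamma$ of $H\in\mathcal R$ has an outer cap $u_{out}$, swept out by shrinking its circles to $D$. The computations of [BSV, §§4.8–4.9] use only that the Hamiltonian is locally a function of the $r_k$. They give
$$\mathcal A(\gamma,u_{out})=H+\sum v_kr_k,\qquad 0\le\deg-2\sum\lceil v_k\rceil\le2n.\tag{3.1}$$
Here $\deg$ is the degree of any nearby capped orbit of a small nondegenerate perturbation.

To see the degree bound, compose with the local loop generated by $\sum\lceil v_k\rceil r_k$. The orbit becomes constant. Its linearized flow is the sum of a shear and of rotations by less than a full turn, in the direction of a minimum.

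Let $T_\gamma$ be the affine approximation to $F$ at $\boldsymbol\rho(\gamma)$. At most $n$ indices are active at any point. So (3.1) implies
$$\mathcal A(\gamma,u_{out})=T_\gamma(1,\dots,1),\qquad \mathcal A-\kappa\deg\ge T_\gamma(\sigma_1,\dots,\sigma_N)-4n\kappa-o(1).\tag{3.2}$$
The second statement holds for every cap.

### 3.3. Smooth maxima and barriers

Fix $0<\epsilon<\epsilon_0/2$. Choose a smooth convex function $\chi$ which vanishes exactly on $(-\infty,1-\epsilon/4]$ and has $\chi(1)=1$. For a nonzero vector $x$ with nonnegative entries, define $\|x\|$ by
$$\sum_k\chi(x_k/\|x\|)=1.$$
This function is smooth, convex, nondecreasing and homogeneous of degree one. It has the following properties.

- $\max x\le\|x\|\le\max x/(1-\epsilon/4)$.
- $\partial_k\|x\|>0$ exactly when $x_k>(1-\epsilon/4)\|x\|$.
- The partial derivatives sum to a number in $[1,(1-\epsilon/4)^{-1}]$.
- $\partial_k\|x\|\le1$. Equality holds exactly when $\|x\|=x_k$, that is, when all other entries are at most $(1-\epsilon/4)x_k$.

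The third property follows from Euler's identity. The fourth follows from convexity along the ray from $x$ in the $k$th direction.

**Lemma 3.1.** *Let $H,\psi\in\mathcal R$. After an arbitrarily small perturbation of $H$ in $\mathcal R$, the function $\psi$ takes only countably many values on its periodic points.*

*Proof.* Consider points outside $\mathbb L$ with active set $I$, at which $r_k=0$ exactly for $k\in J\subset I$. Their coordinates $(\rho_k)_{k\in I\setminus J}$ lie in the open set $B_{I,J}\subset\mathbb R^{I\setminus J}$ cut out by these conditions. At such points, elements of $\mathcal R$ are functions on $B_{I,J}$. Periodicity says that the gradient of $H$ on $B_{I,J}$ lies in a fixed lattice.

Every compactly supported function on $B_{I,J}$ comes from $\mathcal R$: extend it to a function of $(\rho_k)_{k\in I}$, and multiply by cutoffs in $\rho_l/\|(\rho_k)_{k\in I}\|$ for $l\notin I$. Perturb $H$ away from a neighbourhood of $\mathbb L$ on which $\psi$ is constant. By the theorems of Sard and Baire, for a generic perturbation every lattice point is a regular value of the gradient on every $B_{I,J}$, outside that neighbourhood. So the solutions are countable. ∎

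### 3.4. Rotating around one component

Fix $i$ and $0<\tau\le1-3\epsilon$. Put
$$\rho'=\big\|\big(\rho_i,\ ((1-\epsilon)\rho_j)_{j\ne i}\big)\big\|.$$
We have $\rho_i\le\rho'$ and $(1-\epsilon)\rho^0\le\rho'\le\rho^0$. For the last inequality, if $\rho'\neq\rho_i$ then every entry is at most $(1-\epsilon)\rho^0/(1-\epsilon/4)$.

Choose a smooth convex $g$ with $g(t)=0$ for $t\le1-\epsilon$, with $g(t)=t-1$ for $t\ge1+\epsilon$, and with $0<g'<1$ in between. Define
$$G=\kappa\lambda_i\tau\,g(\rho'/\tau),\qquad c=\kappa\lambda_i(1-\tau),\qquad \Sigma=\{\rho'=\rho_i\ge(1+\epsilon)\tau\}.$$

**Lemma 3.2.**

1. *$G\in\mathcal R$ is convex in $\boldsymbol\rho$, vanishes on $K_{(1-\epsilon)\tau}$, and satisfies $0\le G\le c$.*
2. *On $U_i$ we have $G+r_i-c\ge0$, with equality exactly on $\Sigma$. The interior of $\Sigma$ contains $\{\rho_i>(1-\epsilon/2)\rho^0,\ \rho_i>(1+\epsilon)\tau\}$, and hence $D_i$.*
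3. *For small $\delta>0$, the set $U=\{G+r_i-c<\delta\}$ has compact closure in $U_i$. The periodic points of $G$ in $\overline U$ are exactly the points of $\Sigma$.*

*Proof.* Parts (1) and (2) follow from the properties of $\|\cdot\|$ and from $g(t)\ge t-1$.

For (3), note that $0\le v_i\le1$, with $v_i=1$ exactly on $\Sigma$. If $v_i=0$, then $\rho'\le(1-\epsilon)\tau$ or $\rho_i\le(1-\epsilon/4)\rho'$. In either case $G-\kappa\lambda_i(\rho_i-\tau)$ is bounded below by a positive constant. On $U_i$ this function is $G+r_i-c$. So for small $\delta$ the set $\overline U$ is compact in $U_i$, and $v_i>0$ on it. On $\overline U\setminus\Sigma$ we then have $0<v_i<1$ and $r_i\ne0$, so there are no periodic points. ∎

## 4. The class of a component

### 4.1. A cocycle representing $[D_i]$

We perturb $G$ in two stages. First replace it by $(1-\eta)G$, with $\eta>0$ small. The only periodic points in $\overline U$ are then those of $D_i$. Next add a much smaller perturbation, to get a nondegenerate $\tilde G\ge0$. Near $D_i$, take this to be the pullback of a Morse function on $D_i$ with a unique local minimum.

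The orbits of $\tilde G$ in $U$ are the critical points of the Morse function. Let $z$ be the minimum with its constant cap. It has degree $2$ and action $c+o(1)$.

**Proposition 4.1.** *Let $\epsilon$ be smaller than a constant depending only on the geometric setup. Then $[D_i]$ lifts to a class $y$ of level $c$ for $G$. For arbitrarily small perturbations as above, $y$ is represented by $\pm z+w$, where $w$ is supported outside $U$ and has action greater than $c$.*

*Proof.* We work over $\mathbb Z$, with honest caps.

**Step 1: the case $\tau=1-3\epsilon$.** Here $c=3\epsilon\kappa\lambda_i$. Assume that $c<\kappa$ and $4\epsilon\kappa\lambda_i<R$. If $\lambda_i>2$, assume also that $\lambda_i\tau>2$.

Fix a neck for $\rho'$ inside $\{(1+\epsilon)\tau<\rho'<1-\epsilon\}$. For generic $\eta$ it contains no orbits, and we take $\tilde G=(1-\eta)G$ there.

Choose a compatible $J_0$ which is of contact type on the neck and preserves each $D_k$. Near $D$, it can be obtained from a metric for which the splittings $TM=TD_I\oplus\bigoplus_{k\in I}ND_k$ are orthogonal. We use regular adapted data with $J$ close to $J_0$.

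By (3.1), (3.2) and convexity, all outer caps have action in $[0,c]$. So a generator of action at least $-o(1)$ has cap $u_{out}\#B$ with $c_1(B)\ge0$. Its degree is at least $2\sum\lceil v_k\rceil+2c_1(B)$. In degrees at most $2$ this leaves four types:

- (i) $v=0$ and $c_1(B)=0$, with action $o(1)$;
- (ii) $v=0$ and $c_1(B)=1$, with degree $2$ and action $2\kappa+o(1)$;
- (iii) the generator $z$;
- (iv) only $v_j\ne0$, for one $j\ne i$, and $c_1(B)=0$, with degree $2$.

In type (iv), $G$ agrees to first order with the convex function $\kappa\lambda_i\tau g((1-\epsilon)\rho_j/\tau)$ of $\rho_j$. By (3.2), the action is at most the value of this function at $\rho_j=1$, up to $o(1)$. That value is $2c/3$.

Let $y$ be the PSS cocycle counting planes with $u(0)\in D_i$, whose Hamiltonian term increases from $0$ to $\tilde G$ through multiples of $\tilde G$. It represents $[D_i]$.

More generally, consider monotone PSS data whose Hamiltonian equals $c+o(1)$ on $D_i$ outside a fixed disc. We claim that no solution has an output of type (i). The output action is the energy plus $\int\partial_sH(u)$. If it tended to zero, the solutions would converge on the fixed disc to a constant in $D_i$. The integral would then be at least $c+o(1)$, a contradiction.

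The same argument applies in one-parameter families. The resulting homotopies have degree $1$, so they could only have outputs of type (i), and therefore vanish. Hence the cocycle $y$ is independent of the data. It is also compatible with continuation between perturbations of $G$.

To compute $y$, put $G^-=\kappa\lambda_i\tau g(\rho_i/\tau)\le G$. This function is supported in $\{r_i<R\}$ and equals $G$ near $D_i$. For $0<t<1$, the function $tG^-$ has only constant orbits, with actions $0$ and $tc$ modulo $2\kappa$. By the claim and (3.1), the PSS cocycle of a perturbation $\tilde G^-$ is $mz$ plus terms of type (ii), for some integer $m$.

Consider the map from the cohomology of $tG^-$ in the action window $(\delta,\kappa)$ to that in the window $(-\delta,\kappa)$, where $0<\delta<tc$. The target is $H^*(M;\mathbb Z)$. The map does not depend on $t$, because no action value crosses an endpoint. For small $t$, Morse theory identifies it with the Gysin map $H^{*-2}(D_i)\to H^*(M)$. So $z$ maps to $\pm[D_i]$. Since $\omega^{n-1}$ pairs nontrivially with $[D_i]$, this class is not torsion, and $m=\pm1$.

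We may take $\tilde G^-\le\tilde G$, with equality and constant continuation data near $D_i$. Continuation then sends $z$ to $z$ plus generators of larger action. By independence of the data and the list above,
$$y=\pm z+w,\qquad\text{with $w$ of type (ii).}$$

**Step 2: if $\lambda_i>2$ then $w=0$.** Take $\mu$ and $\eta$ so small that
$$E:=(1-\mu)(1-\eta)\kappa\lambda_i\tau$$
exceeds $2\kappa$ by a fixed amount. Fix $\eta$ and the perturbation inside the neck. Let the perturbation outside the neck tend to zero, and let $J\to J_0$. Suppose that solutions $u$ with output of type (ii) persist.

The action of the loop $u(s,\cdot)$, capped by $u$, is nondecreasing in $s$. This holds both before and after applying Lemma 2.1. So the action is nonnegative before rescaling, and at most $2\kappa+o(1)$ afterwards. Rescaling adds $E$ to the action of every orbit outside the neck. Therefore the solutions cannot break along any such orbit.

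A subsequence thus converges to a plane followed by cylinders, with nondegenerate asymptotics in $X$, together with sphere bubbles. The limiting Hamiltonian field is tangent to each $D_k$, and $J_0$ preserves each $D_k$. So the plane and cylinders, which do not lie in $D$, meet each $D_k$ nonnegatively.

The total value of $u\cdot\lambda$ is $2$, and each nonconstant sphere contributes at least $2$. There are two cases.

- If there is no such sphere, the plane meets $D_i$. This gives $2\ge\lambda_i$.
- Otherwise there is exactly one, and the plane and cylinders miss $D$. The sphere meets them, so it does not lie in $D$. It must also meet $D_i$, because of the marked point. Again $2\ge\lambda_i$.

Both cases contradict $\lambda_i>2$.

**Step 3: general $\tau$.** Apply Lemma 2.1 with $\mu=\tau/(1-3\epsilon)$. This carries the Hamiltonian of Step 1 to $G$, and its perturbations to perturbations of the required form. The generator $z$ now has action $c+o(1)$. Generators of type (ii) still have action $2\kappa+o(1)$, and they lie near the zero set of $G$, outside $U$. If $\lambda_i\le2$ then $c<2\kappa$, and if $\lambda_i>2$ then $w=0$. The cocycles for different perturbations correspond under continuation, so they define a class of level $c$. ∎

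### 4.2. Local invertibility

Say that $H_0\le H_1$ in $\mathcal R$ *differ inside $\Sigma$* if some $\psi\in\mathcal R$, supported in the interior of $\Sigma$, equals $1$ on the support of $H_1-H_0$.

**Proposition 4.2.** *Suppose in addition that, for some $t\in(0,1)$, the set $\{\psi=t\}$ contains no periodic point of $H_0$. Then for every $p$, multiplication by $y$ is an isomorphism*
$$W^p(H_0,H_1)\longrightarrow W^{p+c}(H_0+G,H_1+G).$$

*Proof.* Put $V=\{\psi>t\}$. All flows from $\mathcal R$ preserve $\psi$. Near $\{\psi=t\}$ we have $H_0=H_1$, and the time-one map of $G$ is the identity. So none of $H_0$, $H_1$, $H_0+G$, $H_1+G$ has a periodic point on that set.

**Confinement.** The map of cones is built from differentials, continuation maps, products, and a homotopy commuting the product with continuation. Before perturbation, all Hamiltonians in these equations lie in $\mathcal R$. On a pair of pants, call the end where $y$ is inserted the *$G$-leg*.

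We claim there is $\hbar>0$ such that, for small perturbations, every solution of energy less than $\hbar$ has two properties.

- It avoids $\{\psi=t\}$, except possibly on the $G$-leg.
- If it lies in $V$ away from the $G$-leg, then its $G$-leg lies in $U$.

Otherwise, take violating solutions with energy and perturbation tending to zero. There is no bubbling. After translating along an end if necessary, they converge to a solution of zero energy, on which $\psi$ is constant.

A violation of the first property yields a periodic orbit on $\{\psi=t\}$ of one of the four Hamiltonians, which is impossible. A violation of the second yields either a periodic orbit of $G$ on $\partial U$, or a solution which has $\psi\ge t$ and meets $\partial U$. Lemma 3.2 excludes both. This proves the claim.

Now work in an action window of length less than $\hbar/2$, with endpoints outside the relevant spectra. Each complex splits into an inner summand, generated by the orbits in $V$, and an outer summand. All the maps respect this splitting.

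The outer summands of both cones are acyclic, since $H_0=H_1$ outside $V$. So it suffices to prove that the inner part of multiplication by $y$ is a quasi-isomorphism for $H=H_0$ and for $H=H_1$. By confinement, only the term $\pm z$ of $y$ contributes to it.

**Untwisting.** Choose $G'\in\mathcal R$ which equals $G+r_i-c$ near $\overline U$ and is positive off $\Sigma$. The form $\beta$ in (F2) has integer periods, so $\beta=d\vartheta$ for a map $\vartheta$ from the pair of pants to $\mathbb R/\mathbb Z$. For a solution $u$ with image in $U$, put
$$u'(\zeta)=\varphi_{r_i}^{\vartheta(\zeta)}\big(u(\zeta)\big),$$
where $\varphi_{r_i}$ is the Hamiltonian flow of $r_i$.

This changes the connection $H\alpha+G\beta$ into $H\alpha+(G+r_i)\beta$. Transform the perturbations and almost complex structures in the same way, and extend them generically outside $U$. We get a bijection with the solutions in $U$ for the triple $(H,G',H+G')$. It preserves energy and regularity, and it preserves orientations up to the induced identification of orientation lines. Confinement holds for the new triple by the same proof.

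We also need to transport caps. Every loop in $U_i$ is homotopic in $U_i$ to a loop in $D_i$: push it off $D$, follow the Liouville flow into $\{r_i<R\}$, and retract. The twisting fixes loops in $D_i$. So twisting such a homotopy transports caps. On the $G$-input and on the output, this lowers degree by $2$ and action by $c$.

The inner part of multiplication by $z$ is thereby identified with that of multiplication by $z'$, where $z'$ is the same minimum, now in degree $0$.

Since $G'\ge0$, the unit for $G'$ has a representative of degree $0$ and action at least $-o(1)$. Its terms in $U$ form a multiple $mz'$. Multiplication by the unit is continuation from $H$ to $H+G'$. Its inner part is a quasi-isomorphism, because $G'=0$ on $V$. So $m$ times multiplication by $z'$ is an isomorphism on inner cohomology, and hence so is multiplication by $z'$.

**Conclusion.** In each degree, the actions of all generators lie in a bounded interval. Finitely many applications of the five lemma prove the proposition for $p$ outside the spectra. The remaining $p$ follow by taking direct limits from the right. ∎

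**Corollary 4.3.** *There is a constant $C$, independent of $\epsilon$, $\tau$, $H_0$ and $H_1$, with the following property. If $H_0\le H_1$ differ inside $\Sigma$, then $[D_i]$ is $C$-invertible on $W(H_0,H_1)$. If moreover $c<2\kappa$, then $W(H_0,H_1)$ is $C$-trivial.*

*Proof.* Add the same small function to $H_0$ and $H_1$. This changes $W$ by an arbitrarily small $Q_+$-linear interleaving. By Lemma 3.1 we may therefore assume that Proposition 4.2 applies. It then applies to every $W_m=W(H_0+mG,H_1+mG)$.

Since $0\le G\le c$, there are continuation maps $W_0^p\to W_m^p$ and $b_m:W_m^{p+mc}\to W_0^p$, whose composites are structure maps. So the kernel and cokernel of $b_m$ are $mc$-trivial. Now $b_1\circ y$ is multiplication by $[D_i]$, and $y$ is an isomorphism. As $c\le\kappa\lambda_i$, the first assertion follows.

Over $\mathbb Z$, the ring $Q_+$ is a finite module over the span of the $e^b$ with $b\ge0$. So there is a homogeneous monic relation
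$$[D_i]^m+\sum_{l=1}^mn_l\,e^{2l}[D_i]^{m-l}=0,\qquad n_l\in\mathbb Z,$$
where $n_l=0$ unless $2l\in A$. Put $Y=y^m+\sum n_le^{2l}y^{m-l}$, with all terms continued to $mG$.

If $c<2\kappa$, the sum has level at least $mc+(2\kappa-c)$, which exceeds $mc$. Thus $Y:W_0^p\to W_m^{p+mc}$ is the isomorphism $y^m$ composed with $1+\nu$, where $\nu$ raises the level by a fixed positive amount. In each degree $W_0^p=0$ for large $p$. So $\nu$ is nilpotent and $Y$ is an isomorphism.

The relation gives $b_m\circ Y=0$, and hence $b_m=0$. Therefore $W_0$ is $2\kappa m$-trivial. ∎

## 5. Proofs

### 5.1. Changing the Hamiltonian outside $K_\sigma$

Fix $\sigma$ and write $I=I_\sigma$. Let $\mathcal H$ be the set of nonnegative elements of $\mathcal R$ which vanish near $K_\sigma$. It is closed under addition. Using functions of $\|\boldsymbol\rho\|$ with $\epsilon$ small, one sees that
$$P^p(K_\sigma)=\varinjlim_{H\in\mathcal H}P^p(H).$$

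**Lemma 5.1.** *There is $\delta>0$ such that every element of $\mathfrak m_\sigma^m$ of degree $j$ lifts to level $\kappa(j-2n)+m\delta-1$ in $P^\bullet(K_\sigma)$.*

*Proof.* For $i\in I$, choose $\tau<\sigma_i$ and $\epsilon$ with $(1-\epsilon)\tau>\sigma$. Then $G\in\mathcal H$, and $[D_i]$ has a lift of level $c>2\kappa$. Let $\delta$ be the least of the numbers $c-2\kappa$. Any class of degree $j-2m$ has level $\kappa(j-2m-2n)$ for the zero Hamiltonian. Multiplying gives the result. ∎

Choose a positive integer $d$ with $2d\in A$, and put $u_i=e^{-2d}[D_i]^d\in Q^0$. In quantum cohomology over $\mathbb Z$, the $u_i$ with $i\in I$ generate a commutative ring which is finite over $\mathbb Z$. By Lemma A.2, the ideal they generate has the same radical as a single element $f$. If $I=\emptyset$ we take $f=0$.

Replace $f$ by a power, so that $f\in\mathfrak m_\sigma$ and $f$ has a lift $\tilde f\in P^1(K_\sigma)$. Fix $b\ge0$ with $f_+=e^bf\in Q_+$.

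**Proposition 5.2.** *There is $C$ such that $f_+$ is $C$-invertible on $W(H_0,H_0+H)$ for all $H_0\in\mathcal R$ and $H\in\mathcal H$.*

*Proof.* Choose $\tau>\sigma$ with $\rho^0>\tau$ on the support of $H$, and then take $\epsilon$ small. Write
$$H=\sum_kH^{(k)},\qquad H^{(k)}=\chi(\rho_k/\|\boldsymbol\rho\|)\,H\in\mathcal H.$$
On the support of $H^{(k)}$ we have $\rho_k\ge(1-\epsilon/4)\rho^0$. By Lemma 3.2(2), this support lies in the interior of the set $\Sigma$ for the index $k$. A product of cutoffs in $\rho_k/\|\boldsymbol\rho\|$ and $\|\boldsymbol\rho\|$ gives a suitable $\psi$.

Add the $H^{(k)}$ to $H_0$ one at a time, and apply Corollary 4.3 to each step.

- If $k\notin I$, then $c=\kappa\lambda_k(1-\tau)<2\kappa$. So the cone is uniformly trivial.
- If $k\in I$, then $[D_k]$ is uniformly invertible on the cone. Some fixed $e^{b'}[D_k]^m$ is a multiple of $f_+$ in $Q_+$. So $f_+$ is uniformly invertible too.

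There are $N$ steps, and the exact sequences of triples finish the proof. ∎

### 5.2. Classes that vanish in quantum cohomology

**Lemma 5.3.** *Given $j$ and $p$, there is $p_1$ such that every degree $j$ element of $\ker(P^p(K_\sigma)\to Q)$ dies at level $p_1$.*

*Proof.* Such an element comes from some $H\in\mathcal H$. Take $\tau$, $\epsilon$ and $H^{(k)}$ as in the last proof, with
$$\sigma<(1-\epsilon/4)(1-\epsilon)\tau,\qquad \tau<(1-\epsilon/4)\min_{i\in I}\sigma_i.$$
Put
$$x=\|(\rho_i)_{i\in I}\|,\qquad x'=\|(\tau,(\rho_k)_{k\notin I})\|,\qquad t=x/x',\qquad h=x\,\chi_1(t).$$
Here $\chi_1$ is smooth and nondecreasing, vanishes exactly on $(-\infty,1-\epsilon]$, and equals $1$ on $[1,\infty)$. If $I=\emptyset$, take $h=0$. Then $h\in\mathcal H$, and $h>0$ on the support of $H^{(i)}$ for each $i\in I$.

The function $h$ is homogeneous of degree one in $(\boldsymbol\rho,\tau)$. So its affine approximation at any point, evaluated at $(\sigma_1,\dots,\sigma_N)$, equals
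$$(\chi_1+t\chi_1')\sum_{i\in I}\sigma_i\,\partial_ix\;-\;t^2\chi_1'\Big(\tau\,\partial_\tau x'+\sum_{k\notin I}\sigma_k\,\partial_kx'\Big).$$
The first sum is at least $\min_I\sigma_i$. The last bracket is at most $\tau/(1-\epsilon/4)$. Also $t\le1$ wherever $\chi_1'\ne0$. Hence the expression is nonnegative.

By (3.2), for every $\ell>0$ the generators of degree $j-1$ for $\ell h$ have action at least $\kappa(j-1-4n)-o(1)$. So $P^{p'}(\ell h)\to Q$ is injective in degree $j$ whenever $p'<\kappa(j-1-4n)$.

For large $\ell$ we have $H\le H':=\ell h+\sum_{k\notin I}H^{(k)}$. As in Proposition 5.2, $W(\ell h,H')$ is $C$-trivial, with $C$ independent of $H$ and $\ell$. So our element comes from $P^{p-C}(\ell h)$. It therefore dies at any level below both $p-C$ and $\kappa(j-1-4n)$. ∎

The next lemma is a quantitative form of an implication in [MSV]. Elements of $Q$ act on $P^\bullet(K)$, with bounded shift, through $P^\bullet(0)$.

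**Lemma 5.4.** *Let $K$ be compact. Suppose a central idempotent $a\in Q^0$ lifts to a positive level in $P^\bullet(K)$. Then there is $C$ such that $a\xi$ dies at level $p-C$ for every $\xi\in\ker(P^p(K)\to Q)$. Moreover $a\cdot SH^*_M(K;\Lambda)=0$.*

*Proof.* Functions of a single smooth function with zero set $K$ give a cofinal commuting family. So (F2) defines products on $P^\bullet(K)$.

Let $\tilde a$ be the lift. At some level $-C$ we have $\tilde a^2=\tilde a=a$. Multiplying by powers of $\tilde a$ shows that $\tilde a^m=a$ at that level, for all $m\ge1$. The level of $\tilde a^m$ tends to infinity. So $aQ$ lifts to every level.

If $\xi$ dies at some level, then $\tilde a^m\xi$ dies at level $p-C$ for large $m$, and so does $a\xi$. Thus $a$ kills the towers of kernels and of cokernels of $P^p(K)\to Q$, up to a bounded shift. Since $a$ is idempotent, the Milnor sequence gives $a\cdot SH^*_M(K;\Lambda)=0$. ∎

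### 5.3. Proof of Theorem B

By Lemma A.1, applied to the telescope with its action filtration, it suffices to prove the following.

**Proposition 5.5.** *In each degree, the groups $P^p=P^p(K_\sigma)$ satisfy:*

**(C1)** *The images of the $P^p$ in $Q$ define the $\mathfrak m_\sigma$-adic topology.*

**(C2)** *For each $p$ there is $p'$ such that $\ker(P^{p'}\to Q)$ dies at level $p$.*

*If $\Bbbk$ is Artinian, one can take $p'-p$ independent of $p$ and of the degree.*

*Proof.* Fix the degree $j$. For $p\ge p_0:=\kappa(j+1)$, the group $P^p(0)$ vanishes in degrees $j$ and $j+1$. So $P^p=\varinjlim_HW^p(0,H)$ in degree $j$.

The operators $f$ and $\tilde f$ agree after a bounded shift. Proposition 5.2 therefore gives $C\ge1$ with the following property. For $p\ge p_0$ and $\xi\in P^{p+C}$, there is $\xi'\in P^p$ with $\xi=\tilde f\xi'$ at level $p-C$.

Start from $\xi=\xi_0\in P^{p_0+mC}$ and iterate, to get $\xi_l\in P^{p_0+(m-l)C}$ for $l\le m$. The identity $\tilde f^{\,l}\xi_l=\tilde f^{\,l-1}\xi_{l-1}$ holds at level $p_0+(m-l-1)C+l-1$. Since $C\ge1$, we obtain
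$$\xi=\tilde f^{\,m}\xi_m\quad\text{at level }p_0-C+m-1,\qquad \xi_m\in P^{p_0}.\tag{5.1}$$
In particular the image of $\xi$ lies in $\mathfrak m_\sigma^m$. Together with Lemma 5.1, this proves (C1).

Because $Q^j$ is Noetherian, a fixed power $f^{m_0}$ kills all its $f$-power torsion. Suppose that $\xi$ maps to zero in $Q$, and that $m\ge m_0$. Then $\tilde f^{\,m_0}\xi_m\in P^{p_0}$ also maps to zero. By Lemma 5.3 it dies at a fixed level $p_1$. So $\tilde f^{\,m}\xi_m$ dies at level $p_1+m-m_0$. Both this level and the level in (5.1) tend to infinity with $m$, which proves (C2).

Finally let $\Bbbk$ be Artinian, and let $a$ be the sum of the $a_S$ with $S\cap I=\emptyset$. Take $\xi\in\ker(P^p\to Q)$. The class $1-a$ lies in every power of $\mathfrak m_\sigma$. By Lemmas 5.1 and 5.4, $(1-a)\xi$ dies after a bounded shift.

On $aQ$ the element $f$ is nilpotent. By Proposition 5.2, $a$ kills $W(0,H)$ after a bounded shift. So $a\xi$ comes, after a bounded shift, from $P^\bullet(0)$. That group injects into $Q$, so $a\xi$ dies as well. ∎

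### 5.4. Proof of Theorem A

We recall the construction in [BSV, §5.2]. It starts from the telescope $T$ of a monotone sequence $H_m$, adapted to a neck for a smoothing $\rho^R$ of $\rho^0$. On the neck, $H_m=\ell_m\rho^R+\nu_m$, where $\ell_m$ increases to infinity and $\nu_m$ decreases. The same formula holds outside the neck up to a small perturbation, which we take to have $C^0$-norm at most $1$.

The complex $\widetilde{SC}_\Lambda$ is the homotopy inverse limit over $s$ of the truncations of $\mathcal F_{\ge s}T$ to degrees less than $s$. Here $\mathcal F$ is an auxiliary filtration. Every element of $CF(H_m)$ is carried into $\mathcal F_{\ge s}$ by a long enough continuation. The truncations contain only orbits inside the neck. They are filtered by $u\cdot\lambda/a_0$, where $u$ is the fractional cap.

Apply Lemma 2.1 and let $\mu\to0$. The actions $\mathcal A^\mu$ converge, uniformly on each $CF(H_m)$, to a function $\mathcal A^0$. Each $\mathcal A^\mu$ filters $T$, so $\mathcal A^0$ does too. Inside the neck, $\mathcal A^0=\kappa\,u\cdot\lambda$. Thus $\mathcal A^0$ extends the filtration of [BSV], up to the factor $\kappa a_0$.

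Write $T^{>p}$ for the resulting subcomplexes. The inclusion $\mathcal F_{\ge s}T\cap T^{>p}\subset T^{>p}$ is a quasi-isomorphism, by the cofinality property above [BSV, §A.2]. Truncation does not affect cohomology in degrees below $s-1$. So by the Milnor sequence, the corresponding filtered piece of $\widetilde{SC}_\Lambda$ has cohomology
$$H^*(T^{>p})=\varinjlim_mV_m^p,\qquad V_m^p=H^*\big(CF(H_m)^{\mathcal A^0>p}\big),$$
compatibly with the maps to $Q$.

Given $m\le m'$, choose $\mu$ so small that, for both indices, $|\mathcal A^\mu-\mathcal A^0|<1$ and $H^\mu$ is within $2$ of $\ell\rho^R$. Lemma 2.1 then gives $4$-interleavings of $V_m^\bullet$ with $P^\bullet(\ell_m\rho^R)$, and of $V_{m'}^\bullet$ with $P^\bullet(\ell_{m'}\rho^R)$. They are compatible with continuation and with the maps to $Q$. Moreover
$$\varinjlim_mP^p(\ell_m\rho^R)=P^p(\mathbb L).$$
So (C1) passes from $P^\bullet(\mathbb L)$ to $H^*(T^{>\bullet})$.

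For (C2), take $p,p'$ as in Proposition 5.5 with $\sigma=0$, and fix $m$. The map $P^{p'+1}(\ell_m\rho^R)\to P^{p'}(\ell_m\rho^R)$ factors through the filtered cohomology of one nondegenerate Hamiltonian. That group is finitely generated in each degree. Since $\Bbbk$ is Noetherian, a single $m'$ kills all of $\ker(P^{p'+1}(\ell_m\rho^R)\to Q)$ at level $p$, in the given degree.

Now choose $\mu$ for this pair $m,m'$. It follows that $\ker(V_m^{p'+5}\to Q)$ dies in $V_{m'}^{p-4}$. This proves (C2), including its uniform version for Artinian $\Bbbk$. Lemma A.1 completes the proof. ∎

### 5.5. Proof of Theorem C

Put $a=a_S$, $\sigma=\sigma(S)$ and $Y=\{\rho^0=\sigma\}$. Since $S\cap I_\sigma=\emptyset$, the element $f$ is nilpotent on $aQ$. By Proposition 5.2, $a$ kills every $W(H_0-H',H_0)$ after a uniform shift. Hence there is $C$ with
$$c(a;H_0-H')\ge c(a;H_0)-C\qquad(H_0\in\mathcal R,\ H'\in\mathcal H).\tag{5.2}$$

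Let $H$ be smooth and positive on $Y$. We first find $L\in\mathcal R$ such that $L<H$ on $K_\sigma$ and $c(a;mL)$ is bounded below, independently of $m\ge1$. If $\sigma=0$, take $L=0$.

Otherwise choose $i\in S$ with $\sigma_i=\sigma$, and take $G$ with $(1+\epsilon)\tau<\sigma$. Put $L_0=G-c+2\kappa$. Since $\rho'\le\rho^0$, we have $L_0\le0$ on $Y$ and $L_0<0$ on $K_\sigma\setminus Y$. So $L=m_1dL_0$ is less than $H$ on $K_\sigma$ for a large integer $m_1$.

The class $e^{-2dm}y^{dm}$ is a lift of $u_i^m$ of level $0$ for $mdL_0$. As $u_i$ is invertible on $aQ$, the idempotent $a$ is the product of $u_i^m$ with a class of degree $0$. Every such class has level $-2n\kappa$ for the zero Hamiltonian. Thus $c(a;mL)\ge-2n\kappa$.

In either case, choose $H'\in\mathcal H$ with $L-H'\le H$ everywhere. By (5.2), $c(a;mH)\ge-2n\kappa-C$ for all $m$. Adding constants to $H$ shows that $Y$ is $a$-superheavy.

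Finally, let $K'$ be compact and disjoint from $Y$. Choose $H$ negative on $K'$ and greater than $1$ on $Y$. Then $c(a;mH)>0$ for large $m$, so $a$ lifts to a positive level in $P^\bullet(K')$. Lemma 5.4 gives $a\cdot SH^*_M(K';\Lambda)=0$. ∎

## Appendix A. Algebraic background

**Lemma A.1.** *Let $F^p$ be a decreasing filtration of a complex $\mathcal C$. Put $P^p=H^*(F^p)$, and suppose that $\varinjlim P^p=H^*(\mathcal C)=Q$. If (C1) and (C2) hold, then*
$$H^*\big(\varprojlim\mathcal C/F^p\big)=\widehat Q_\sigma.$$
*If the filtration is indexed by $\mathbb Z$, its spectral sequence converges to $\widehat Q_\sigma$. It degenerates at a finite page when $p'-p$ is constant.*

*Proof.* There are exact sequences
$$0\to Q/\operatorname{im}P^p\to H^*(\mathcal C/F^p)\to\ker(P^p\to Q)[1]\to0.$$
The right-hand tower is pro-zero by (C2). The left-hand tower has surjective maps, and its limit is $\widehat Q_\sigma$ by (C1). The Milnor sequence gives the first assertion.

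Let $x\in H^*(F^p/F^{p+1})$ survive to the $r$th page. Then its boundary in $P^{p+1}$ comes from $P^{p+r}$, and it maps to zero in $Q$. For $r$ large in terms of $p$ and the degree, (C2) forces this boundary to vanish. So $x$ lifts to $P^p$ and supports no further differential.

The classes that are eventually hit are those coming from $\ker(P^p\to Q)$. Hence $E_\infty^p=\operatorname{im}P^p/\operatorname{im}P^{p+1}$. By (C1), these are the graded pieces of a complete, separated and exhaustive filtration of $\widehat Q_\sigma$. If $p'-p$ is constant, so is the bound on $r$. ∎

The following is a standard consequence of the finiteness of class numbers.

**Lemma A.2.** *In a commutative ring $B$ which is finite over $\mathbb Z$, every ideal $\mathfrak a$ has the same radical as a principal ideal.*

*Proof.* We may assume that $B$ is reduced. Then $B$ has finite index $m$ in a product $\tilde B$ of rings of integers and finite fields. Some power of $\mathfrak a\tilde B$ is principal, say with generator $x$.

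Replace $x$ by a power which is idempotent in the finite ring $\tilde B/m\tilde B$. The zero set of this idempotent is the preimage of a subset of the finite discrete space $\operatorname{Spec}(B/m\tilde B)$. So the idempotent comes from $B/m\tilde B$, and therefore $x\in B$. Since $\operatorname{Spec}\tilde B\to\operatorname{Spec}B$ is surjective, $x$ and $\mathfrak a$ have the same zero set. ∎
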